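\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{framed}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cH{{\mathcal H}}
\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}
\def\cV{{\mathcal V}}
\def\ep{\varepsilon}
\def\div{\mathop{\rm div}\nolimits}
\def\du{\delta\!u}
\def\dX{\delta\!X}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]

\begin{document}
\title[Finite energy solutions in vacuum]{Uniqueness of finite energy solutions to the two-dimensional incompressible Navier-Stokes equations in vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the two-dimensional inhomogeneous incompressible Navier-Stokes equations have exactly one global weak solution whenever the initial density is bounded, nonnegative and not identically zero, and \emph{the initial kinetic energy is finite}. The fluid domain may be bounded, periodic or the whole plane. Nothing is assumed on the vacuum region or on the density at infinity, and uniqueness holds in the entire energy class, even if the energy inequality is not imposed. For constant viscosity, this settles the uniqueness problem for the weak solutions of P.-L. Lions. The solution satisfies the energy equality and depends continuously on the data. As an application, any drop of fluid in vacuum has a unique evolution, which preserves the topology and the Hausdorff dimension of its boundary.
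\end{abstract}
\maketitle

\section{Introduction}

For a homogeneous incompressible viscous fluid in two dimensions, finite kinetic energy is all that is needed to determine the motion. Indeed, by the results of O. Ladyzhenskaya \cite{Lad} and of J.-L. Lions and G. Prodi \cite{LP}, any divergence free velocity in $L_2$ generates one and only one solution in $L_\infty(0,T;L_2)\cap L_2(0,T;H^1)$. This paper deals with the same question when the density is variable and may vanish. The density $\rho\geq0$, the velocity $v$ and the pressure $P$ then obey
$$
\begin{array}{lcl}
\rho_t+\div(\rho v)=0 & \mbox{in} & \R_+\times\Omega,\\[1ex]
(\rho v)_t+\div(\rho v\otimes v)-\mu\Delta v+\nabla P=0 & \mbox{in} & \R_+\times\Omega,\\[1ex]
\div v=0 & \mbox{in} & \R_+\times\Omega.
\end{array}\leqno(INS)
$$
Here $\Omega$ is a $\cC^2$ bounded domain of $\R^2$ (with $v=0$ on the boundary), the torus $\T^2$ or the plane $\R^2$. The viscosity $\mu$ is a positive constant. We take $\mu=1$, as we may after replacing $(\rho,v,P)$ by $(\rho,\mu^{-1}v,\mu^{-2}P)(t/\mu,x)$.

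Smooth solutions preserve the bounds of the density and satisfy
\begin{equation}\label{eq:balance}
\frac12\frac d{dt}\int_\Omega\rho|v|^2\,dx+\int_\Omega|\nabla v|^2\,dx=0.
\end{equation}
The natural assumptions on the data are thus
\begin{equation}\label{eq:data}
0\leq\rho_0\leq\rho^*<\infty,\qquad\rho_0\not\equiv0\qquad\hbox{and}\qquad\sqrt{\rho_0}\,v_0\in L_2(\Omega).
\end{equation}
Global weak solutions were constructed by A. Kazhikhov (see \cite{AKM}) for positive densities, then by J. Simon \cite{S} and P.-L. Lions \cite{PLL} with vacuum. Their uniqueness in dimension two is posed as an open problem in \cite{PLL}, page 31. The known answers fall into three groups.
\begin{itemize}
\item \emph{Density bounded away from zero.} Uniqueness for discontinuous densities was obtained by R. Danchin and P.B. Mucha \cite{DM-arma} for regular velocities, and by M. Paicu, P. Zhang and Z. Zhang \cite{PZZ} for $v_0\in H^s(\R^2)$, $s>0$. The case $v_0\in L_2(\R^2)$ was solved by T. Hao, F. Shao, D. Wei and Z. Zhang \cite{HSWZ} (see also \cite{CDSV,Sk}). H. Wang \cite{W} has extended it to bounded domains.
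\smallbreak
\item \emph{Vacuum and $H^1$ velocity.} In a bounded domain or in the torus, Danchin and Mucha \cite{DM} proved that any bounded nonnegative density and any divergence free $v_0\in H^1_0$ generate a global solution, which is unique in a class of solutions with $\nabla v\in L_1(0,T;L_\infty)$. In the plane, uniqueness and weak-strong uniqueness are known under additional conditions on $\rho_0$, such as compact support or a uniform lower bound on the local mass \cite{PT,HSWZ-patch}.
\smallbreak
\item \emph{Vacuum and critical velocity.} Let $\rho_0$ be the characteristic function of a bounded Lipschitz domain of $\R^2$. S. \v Skondri\'c and A. Violini \cite{SV} treated the case $v_0\in\dot B^0_{2,1}$. Violini \cite{V} then reached $v_0\in L_2(\R^2)$, with uniqueness among the solutions that satisfy a family of time weighted higher order estimates.
\end{itemize}
For a general bounded density with vacuum and $v_0\in L_2$, solutions that are regular for positive times have been constructed in \cite{HSWZ,W}. Their uniqueness is left open in both papers.

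\medbreak
Our aim is to prove existence and uniqueness under the sole assumption \eqref{eq:data}, in the three geometries. Compared with the two-dimensional theorem of \cite{DM},
\begin{itemize}
\item the condition $v_0\in H^1_0$ is replaced by $\sqrt{\rho_0}\,v_0\in L_2$;
\item uniqueness holds among \underline{all} weak solutions with bounded density, bounded energy and finite dissipation;
\item the whole plane is allowed, with no condition on $\rho_0$ at infinity.
\end{itemize}
The proof compares the Lagrangian velocities of two solutions, one derivative below the energy level. It does not involve the gradient of the flows, and needs no Lipschitz bound on the velocity.

\medbreak
We write $\|\cdot\|_p$ for the norm of $L_p(\Omega)$, $(\cdot,\cdot)$ for the scalar product of $L_2(\Omega)$, and $A\lesssim B$ for $A\leq CB$. The set of smooth divergence free vector fields with compact support in $\Omega$ is denoted by $\cV$. According to the three cases for $\Omega$, the space $V$ consists of the divergence free fields of $H^1_0(\Omega)$, those of $H^1(\T^2)$, or those of $H^1_{loc}(\R^2)$ with $\nabla v\in L_2$. In the last case its norm is $\|\nabla v\|_2+\|v\|_{L_2(B(0,1))}$.

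We fix an even nonnegative function $\theta\in\cC_c^\infty(\R^2)$ with integral $1$ and set $\theta_\ep:=\ep^{-2}\theta(\cdot/\ep)$. On $\R^2$ and $\T^2$, the Plancherel identity and the Cauchy-Schwarz inequality give for all $\ep>0$,
\begin{equation}\label{eq:moll}
\|f-\theta_\ep*f\|_2\lesssim\ep\|\nabla f\|_2\quad\hbox{and}\quad
\|\nabla(\theta_\ep*f)\|_\infty\lesssim\log^{\frac12}\Bigl(e+\frac1\ep\Bigr)\|\nabla f\|_{H^1}.
\end{equation}

\medbreak
The results are stated in Section \ref{s:results}. Existence is proved in Section \ref{s:existence} and uniqueness in Section \ref{s:uniqueness}. The appendix contains the proof of an approximation lemma for divergence free vector fields, which is required only for the whole plane.


\section{Results}\label{s:results}

We call $(\rho,v)$ a \emph{finite energy solution} on $[0,T)$ with data $(\rho_0,v_0)$ if
$$
0\leq\rho\in L_\infty((0,T)\times\Omega),\qquad v\in L_2(0,T;V),\qquad\sqrt\rho\,v\in L_\infty(0,T;L_2),
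$$
if the mass equation holds with initial value $\rho_0$ in the sense of distributions on $[0,T)\times\Omega$, and if for all $\phi\in\cV$ and almost all $t\in(0,T)$,
\begin{equation}\label{eq:weak}
\bigl((\rho v)(t),\phi\bigr)=(\rho_0v_0,\phi)+\int_0^t\bigl((\rho v,v\cdot\nabla\phi)-(\nabla v,\nabla\phi)\bigr)\,d\tau.
\end{equation}
The solution is global if this is true for all finite $T$. No energy inequality is required. In particular, the weak solutions of \cite{PLL} belong to this class.

Let $\cH:=L_2(\Omega,\rho_0\,dy;\R^2)$, with scalar product $\langle a,b\rangle:=\int_\Omega\rho_0\,a\cdot b\,dy$, and let $\Pi$ be the orthogonal projector of $\cH$ onto the closure of $\cV$. The initial velocity enters \eqref{eq:weak} only through $\Pi v_0$. The equality $\Pi v_0=v_0$ is the form taken by the constraint $\div v_0=0$ in presence of vacuum.

\begin{framed}
\begin{thm}\label{thm:main}
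Let $\Omega$ be a $\cC^2$ bounded domain of $\R^2$, the torus $\T^2$ or the plane $\R^2$, and let $(\rho_0,v_0)$ satisfy \eqref{eq:data}. Then $(INS)$ has a global finite energy solution $(\rho,v)$, and every finite energy solution on some interval $[0,T)$ with the same data coincides with it.

Moreover, $\rho\in\cC(\R_+;L_{p,loc})$ for all finite $p$, $\sqrt\rho\,v\in\cC(\R_+;L_2)$, and
\begin{equation}\label{eq:energy}
\|(\sqrt\rho\,v)(t)\|_2^2+2\int_0^t\|\nabla v\|_2^2\,d\tau=\|\sqrt{\rho_0}\,\Pi v_0\|_2^2\quad\hbox{for all }\ t\geq0.
\end{equation}
The velocity and the associated pressure satisfy
$$\sqrt t\,\nabla v\in L_\infty(\R_+;L_2)\quad\hbox{and}\quad\sqrt t\,\nabla^2v,\ \sqrt t\,\nabla P\in L_2(\R_+;L_2).$$
\end{thm}
\end{framed}

Every finite energy solution has a measure preserving flow $X$ in the sense of DiPerna and Lions (see Subsection \ref{ss:flow}). We denote by $u$ the Lagrangian velocity, so that
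\begin{equation}\label{eq:flow}
u(t,y):=v(t,X(t,y))\quad\hbox{and}\quad X(t,y)=y+\int_0^tu(\tau,y)\,d\tau.
\end{equation}
The second theorem completes the well-posedness of the problem.

\begin{framed}
\begin{thm}\label{thm:stab}
All the data below are assumed to satisfy \eqref{eq:data} with the same $\rho^*$.

{\rm(i)} Suppose that $\rho_0^n\to\rho_0$ almost everywhere, that $\sqrt{\rho_0^n}\,v_0^n\to\sqrt{\rho_0}\,v_0$ in $L_2$, and that $\Pi v_0=v_0$. Then for all $t>0$ and $p<\infty$,
\begin{equation}\label{eq:conv}
\begin{gathered}
\rho^n(t)\to\rho(t)\ \hbox{ in }L_{p,loc},\qquad(\sqrt{\rho^n}\,v^n)(t)\to(\sqrt\rho\,v)(t)\ \hbox{ in }L_2,\\
\nabla v^n\to\nabla v\ \hbox{ in }L_2((0,t)\times\Omega).
\end{gathered}
\end{equation}

{\rm(ii)} Consider data $(\rho_0,v_0^1)$ and $(\rho_0,v_0^2)$ such that, for some $\kappa\geq0$,
\begin{equation}\label{eq:kappa}
|\langle v_0^1-v_0^2,\phi\rangle|\leq\kappa\|\nabla\phi\|_2\quad\hbox{for all }\ \phi\in\cV.
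\end{equation}
Then for all $T>0$,
\begin{equation}\label{eq:holder}
\int_0^T\|u^1-u^2\|_\cH^2\,dt\leq C\kappa^{2\alpha},
\end{equation}
where $C$ and $\alpha>0$ depend only on $\Omega$, $T$, $\rho^*$ and a bound for the initial energies.
\end{thm}
\end{framed}

Let us apply Theorem \ref{thm:main} to the drop of fluid in vacuum considered in \cite{PLL}, page 34. For a bounded Lipschitz drop in $\R^2$ and the solutions studied in \cite{V}, the H\"older continuity of the flow and the preservation of the dimension were proved in that paper.

\begin{framed}
\begin{cor}\label{cor:drop}
Under the hypotheses of Theorem \ref{thm:main}, $X(t,\cdot)$ is a homeomorphism of $\overline\Omega$ for all $t\geq0$. This map and its inverse are locally H\"older continuous with any exponent less than $1$.

In particular, let $\rho_0=1_{D_0}$ for some measurable set $D_0\subset\Omega$ of positive measure, and let $v_0\in L_2(D_0)$. Then the unique finite energy solution satisfies $\rho(t)=1_{D_t}$ with $D_t:=X(t,D_0)$, and $\partial D_t$ is homeomorphic to $\partial D_0$ and has the same Hausdorff dimension.
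\end{cor}
\end{framed}

\begin{proof}
We split the velocity in frequency, as J.-Y. Chemin and N. Lerner \cite{CL} did for constant density. For $0<\delta<1/2$, set $v_\delta:=\theta_\delta*v$. If $\Omega$ has a boundary, we first extend $v$ by an operator that is bounded on $H^1$ and on $H^2$. By \eqref{eq:moll} and the Morrey and Ladyzhenskaya inequalities, and because $\theta$ is even,
$$
\begin{aligned}
\|\nabla v_\delta\|_{L_\infty(\R^2)}&\lesssim\min\bigl(\delta^{-1}\|\nabla v\|_2,\ |\log\delta|^{\frac12}\|\nabla v\|_{H^1}\bigr),\\
\|v-v_\delta\|_\infty&\lesssim\min\bigl((\delta\|\nabla v\|_2\|\nabla v\|_{H^1})^{\frac12},\ \delta\|\nabla v\|_{H^1}\bigr).
\end{aligned}
$$
We use the first entries for $t<\delta^2$ and the second ones for $t>\delta^2$. As $\sqrt t\,\nabla v\in L_2(0,T;H^1)$, we have $\int_{\delta^2}^T\|\nabla v\|_{H^1}dt=o(|\log\delta|^{1/2})$ when $\delta\to0$. Hence
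$$
\int_0^T\|\nabla v_\delta\|_{L_\infty(\R^2)}\,dt=o(|\log\delta|)\quad\hbox{and}\quad
\int_0^T\|v-v_\delta\|_\infty\,dt\lesssim\delta|\log\delta|^{\frac12}.
$$
The field $v$ is continuous in $x$ for almost all $t$, and $v/(1+|x|)\in L_1(0,T;L_\infty)$. So Carath\'eodory's theorem provides an integral curve through each point of $[0,T]\times\overline\Omega$. By Gronwall's lemma, two integral curves that are at distance at most $\delta$ at some time remain at distance at most $\delta^{1-o(1)}$ on $[0,T]$. This gives forward and backward uniqueness of the curves, and the H\"older bounds. The statement on the drop follows because $\rho(t)=\rho_0\circ X(t)^{-1}$, and because a $\beta$-H\"older map increases the Hausdorff dimension by a factor $1/\beta$ at most.
\end{proof}

\begin{rmk}
The condition $\rho_0\not\equiv0$ cannot be removed if $\Omega$ is $\T^2$ or $\R^2$, since any bounded function of time is a solution when the density is zero. We make no claim for density dependent viscosities, which the existence theory of \cite{PLL} also covers, nor in dimension three.
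\end{rmk}

\begin{rmk}
For the data considered in \cite{DM}, Theorem \ref{thm:main} shows that every finite energy solution is the one constructed there. It thus has the additional regularity proved in \cite{DM}, and preserves $\cC^{1,\alpha}$ interfaces.
\end{rmk}

Let us explain the proof of uniqueness. The relative energy method used in \cite{HSWZ,V,W} estimates $\sqrt\rho\,(v^1-v^2)$ in $L_\infty(0,T;L_2)$. It relies on a Ladyzhenskaya inequality with weight $\rho$. For a general density that inequality has a logarithmic correction (see \cite{DM}), and data of finite energy leave no spare regularity to compensate for it at $t=0$.

We start instead from the following form of the momentum equation, in which inertia is written in Lagrangian coordinates and viscosity in Eulerian coordinates:
\begin{equation}\label{eq:mixed}
\langle u_t,\phi\circ X\rangle+(\nabla v,\nabla\phi)=0\quad\hbox{for all }\ \phi\in\cV.
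\end{equation}
Given two solutions with the same initial density, set
$$\du:=u^1-u^2,\qquad\dX:=X^1-X^2\qquad\hbox{and}\qquad[f]:=f\circ X^1-f\circ X^2.$$
We measure $\du$ by means of the solution $\psi(t)\in V$ of the steady Stokes problem
\begin{equation}\label{eq:psi}
(\nabla\psi,\nabla\phi)=\langle\du,\phi\circ X^1\rangle\quad\hbox{for all }\ \phi\in\cV.
\end{equation}
A formal computation gives
\begin{equation}\label{eq:formal}
\frac12\frac d{dt}\|\nabla\psi\|_2^2+\|\du\|_\cH^2
=\langle\du,(v^1\cdot\nabla\psi)\circ X^1\rangle+\langle\du,[v^2]\rangle-\langle u^2_t,[\psi]\rangle.
\end{equation}
The dissipation $\|\du\|_\cH^2$ controls $\|\nabla^2\psi\|_2^2$, and this only uses the \emph{upper} bound of the density. The first term on the right has a Jacobian structure, and is estimated without loss. In the other two, $v^2$ and $\psi$ have two derivatives in $L_2$, so they miss being Lipschitz only by the square root of a logarithm. Furthermore, $\|\dX\|_\cH^2\leq t\int_0^t\|\du\|_\cH^2\,d\tau$, and the factor $t$ is exactly the weight that makes $\|u^2_t\|_\cH^2$ integrable. As a result, $Y:=\|\nabla\psi\|_2^2+\int_0^t\|\du\|_\cH^2\,d\tau$ satisfies
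$$
Y'\leq\gamma\,Y\log(e+1/Y)\quad\hbox{with }\ \gamma\in L_1(0,T),
$$
and Osgood's lemma applies. Only the energy bounds are used for the first solution.

Several ingredients have been used before. D. Hoff \cite{H} compared compressible flows along their trajectories by a duality argument. The distance $\|\dX\|_\cH$ is the one in G. Loeper's method \cite{Lo}, which was adapted to viscous fluids in \cite{HMMM,PV}. Estimates below the energy level appear for instance in \cite{LTX}. What is new here is Identity \eqref{eq:formal}. As for existence, the time weighted estimate that we need is due to B. L\"u, X. Shi and X. Zhong \cite{LSZ} in the plane (see also \cite{HSWZ}, and \cite{W} for bounded domains). We include its short proof.

In the plane there is one more difficulty. To obtain \eqref{eq:formal}, one must take $\phi=v^1-v^2$ in \eqref{eq:psi}, although this field may grow at infinity in the vacuum. So $\cV$ has to be dense in the energy space. In other unbounded geometries, the failure of such a property is a known source of nonuniqueness \cite{Hey}. We prove that it holds for every bounded density.


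\section{The proof of existence in Theorem \ref{thm:main}}\label{s:existence}

In this section we construct a solution whose Lagrangian velocity satisfies $\sqrt t\,u_t\in L_2(\R_+;\cH)$. The first two subsections also serve for uniqueness.

\subsection{The Lagrangian velocity}\label{ss:flow}

Let $v\in L_2(0,T;V)$. We regard $v$ as a divergence free field on $\R^2$, extending it by zero or by periodicity if necessary. Then $v\in L_1(0,T;W^1_{1,loc})$ and
$$v/(1+|x|)\in L_1(0,T;L_1(\R^2))+L_1(0,T;L_\infty(\R^2)).$$
In the plane, this is because $\theta*v$ is Lipschitz and $v-\theta*v$ is in $L_2$. Under these conditions, the theory of R. DiPerna and P.-L. Lions \cite{DL} provides a flow $X$ with the following properties:
\begin{itemize}
\item \eqref{eq:flow} holds for almost all $y$ and all $t$;
\item $X(t)$ preserves the Lebesgue measure and is invertible up to null sets;
\item for $f_0\in L_\infty(\R^2)$, the function $f_0\circ X(t)^{-1}$ is the only bounded distributional solution of $f_t+\div(fv)=0$ with initial value $f_0$.
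\end{itemize}
If $\Omega$ is a bounded domain, then $1_\Omega$ is a stationary solution, so that $X(t)$ preserves $\Omega$. In the periodic case, $X(t,y)-y$ is periodic and $X(t)$ induces a measure preserving map of $\T^2$. In all cases, $f\mapsto f\circ X(t)$ is a unitary operator on $L_2(\Omega)$. It is strongly continuous in $t$, hence so is its inverse.

Now let $(\rho,v)$ be a finite energy solution. If $\Omega$ has a boundary, Hardy's inequality shows that the extension of $\rho$ by zero solves the mass equation in $\R^2$. Therefore, in the three cases,
$$
\rho(t)=\rho_0\circ X(t)^{-1}\quad\hbox{and}\quad\|u(t)\|_\cH=\|(\sqrt\rho\,v)(t)\|_2.
$$
For $\phi\in\cV$, the map $t\mapsto\phi\circ X(t)$ is Lipschitz with values in $\cH$, and its derivative is $(v\cdot\nabla\phi)\circ X$. Equality \eqref{eq:weak} reads
\begin{equation}\label{eq:weakL}
\langle u(t),\phi\circ X(t)\rangle=\langle v_0,\phi\rangle+\int_0^t\bigl(\langle u,(v\cdot\nabla\phi)\circ X\rangle-(\nabla v,\nabla\phi)\bigr)\,d\tau.
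\end{equation}
We say that the solution is \emph{regular} if $\sqrt t\,u_t\in L_2(0,T;\cH)$. In that case one may differentiate \eqref{eq:weakL}, and \eqref{eq:mixed} holds for almost all $t$.

\subsection{Estimates for the Stokes system}

The following lemma enlarges the set of test functions.

\begin{lem}\label{l:density}
Let $0\leq\rho\in L_\infty(\Omega)$, and let $w\in V$ satisfy $\sqrt\rho\,w\in L_2$. There exist $w_n\in\cV$ such that
$$\|\sqrt\rho\,(w_n-w)\|_2+\|\nabla(w_n-w)\|_2\longrightarrow0.$$
\end{lem}
For a bounded domain or the torus, this follows from the classical density of $\cV$ in $V$. The case of the plane is proved in the appendix.

\begin{lem}\label{l:stokes}
Let $X$ be an invertible measure preserving map of $\Omega$. Let $a\in\cH$ and $\psi\in V$ satisfy $(\nabla\psi,\nabla\phi)=\langle a,\phi\circ X\rangle$ for all $\phi\in\cV$. Then $-\Delta\psi+\nabla q=(\rho_0a)\circ X^{-1}$ for some $q$, and
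\begin{equation}\label{eq:stokes}
\|\nabla^2\psi\|_2+\|\nabla q\|_2\leq C\sqrt{\rho^*}\,\|a\|_\cH.
\end{equation}
For all $w\in V$ such that $w\circ X\in\cH$, we have
\begin{equation}\label{eq:test}
(\nabla\psi,\nabla w)=\langle a,w\circ X\rangle.
\end{equation}
For such $w$, the inequality
\begin{equation}\label{eq:tri}
|\langle a,(w\cdot\nabla z)\circ X\rangle|\leq C\sqrt{\rho^*}\,\|\nabla w\|_2\|\nabla\psi\|_2\|a\|_\cH
\end{equation}
holds in the following two cases:
\begin{itemize}
\item[(a)] $z=\psi$ and $w\in H^1(\Omega)$;
\item[(b)] $\Omega$ is $\T^2$ or $\R^2$, and $z=\theta_\ep*\theta_\ep*\psi$ for some $\ep>0$.
\end{itemize}
The constant $C$ depends only on $\Omega$.
\end{lem}

\begin{proof}
The field $j:=(\rho_0a)\circ X^{-1}$ satisfies $\|j\|_2\leq\sqrt{\rho^*}\|a\|_\cH$. So \eqref{eq:stokes} is the $L_2$ regularity estimate for the Stokes system (see \cite{G}, Chapter IV). Equality \eqref{eq:test} follows from Lemma \ref{l:density} with $\rho=\rho_0\circ X^{-1}$.

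It is enough to prove \eqref{eq:tri} for $w\in\cV$. In Case (a), this is because $\nabla z\in L_4$ and $\cV$ is dense in $V\cap H^1$. In Case (b), we use that $\nabla z\in L_\infty$ and Lemma \ref{l:density}. For $w\in\cV$, integration by parts gives, with summation over repeated indices,
$$
(j,w\cdot\nabla z)=(\partial_k\psi,\partial_kw\cdot\nabla z)+(\partial_k\psi,w\cdot\nabla\partial_kz)-\int_\Omega q\,\partial_iw_k\,\partial_kz_i\,dx=:I_1+I_2+I_3.
$$
Clearly $|I_1|\lesssim\|\nabla w\|_2\|\nabla\psi\|_4^2$. In Case (a), $I_2=0$ because $\div w=0$. In Case (b), the kernel $K:=\theta_\ep*\theta_\ep$ is even, whence
$$
I_2=\frac12\int_{\R^2}\int_\Omega\bigl(\partial_k\psi(x)\cdot\partial_k\psi(x-h)\bigr)\bigl(w(x)-w(x-h)\bigr)\cdot\nabla K(h)\,dx\,dh.
$$
We have $\|w-w(\cdot-h)\|_2\leq|h|\,\|\nabla w\|_2$, and $\int|h|\,|\nabla K|\,dh$ is independent of $\ep$. So $I_2$ satisfies the same bound as $I_1$. By Ladyzhenskaya's inequality (note that $\nabla\psi$ has mean zero if $\Omega\neq\R^2$),
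$$|I_1|+|I_2|\lesssim\|\nabla w\|_2\|\nabla\psi\|_2\|\nabla^2\psi\|_2.$$
Since $w$ and $z$ are divergence free,
$$\partial_iw_k\,\partial_kz_i=\det(\nabla w_2,\nabla z_1)-\det(\nabla w_1,\nabla z_2).$$
Recall Wente's inequality \cite{We,CLMS}: on $\R^2$ or $\T^2$, for $g$ smooth with compact support,
$$\biggl|\int f\det(\nabla g,\nabla h)\,dx\biggr|\leq C\|\nabla f\|_2\|\nabla g\|_2\|\nabla h\|_2.$$
It gives $|I_3|\lesssim\|\nabla q\|_2\|\nabla w\|_2\|\nabla\psi\|_2$. If $\Omega$ has a boundary, we apply it after extending $w$ and $\psi$ by zero, and $q$ (taken with mean zero) to a function of $H^1(\R^2)$. Now \eqref{eq:tri} follows from \eqref{eq:stokes}.
\end{proof}

\subsection{The gain of Sobolev regularity}

Suppose that $0<\inf\rho_0\leq\rho_0\leq\rho^*$ and that $v_0\in\cV$. It is known that $(INS)$ then has a global solution such that, for all $T>0$,
\begin{equation}\label{eq:strong}
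v\in L_\infty(0,T;H^1)\cap L_2(0,T;H^2)\quad\hbox{and}\quad v_t,\nabla P\in L_2(0,T;L_2).
\end{equation}
We refer to \cite{AKM} or \cite[Theorem 2.1]{DM} for bounded domains and the torus, and to \cite{PZZ} for the plane.

\begin{prop}\label{p:apriori}
Such a solution is regular. With $E_0:=\|v_0\|_\cH^2$ and $C=C(\Omega)$, it satisfies
\begin{equation}\label{eq:bounds}
\begin{gathered}
\|u(t)\|_\cH^2+2\int_0^t\|\nabla v\|_2^2\,d\tau\leq E_0\quad\hbox{for all }\ t>0,\\
\|\sqrt t\,\nabla v\|^2_{L_\infty(\R_+;L_2)}+\|\sqrt t\,u_t\|^2_{L_2(\R_+;\cH)}\leq E_0\exp(C\rho^*E_0).
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
The first line is \eqref{eq:balance}. Approximating $v$ by smooth functions in $L_2(0,T;H^2)\cap H^1(0,T;L_2)$, and using that $X$ preserves the measure, we get $u_t=(v_t+v\cdot\nabla v)\circ X$. In particular the solution is regular. Testing the momentum equation by $v_t$, as \eqref{eq:strong} permits, gives
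$$
\frac12\frac d{dt}\|\nabla v\|_2^2+\|u_t\|_\cH^2=\langle u_t,(v\cdot\nabla v)\circ X\rangle.
$$
In view of \eqref{eq:mixed}, we may apply \eqref{eq:tri} with $a=-u_t$ and $\psi=w=v$. Hence
$$
\frac d{dt}\bigl(t\|\nabla v\|_2^2\bigr)+t\|u_t\|_\cH^2\leq\|\nabla v\|_2^2+C\rho^*\|\nabla v\|_2^2\;t\|\nabla v\|_2^2,
$$
and we conclude by Gronwall's lemma.
\end{proof}

\subsection{The proof of existence}

Existence and continuous dependence will both follow from the next compactness statement.

\begin{prop}\label{p:compact}
Let the data be as in Theorem \ref{thm:stab} {\rm(i)}. Let $(\rho^n,v^n)$ be global regular solutions with data $(\rho_0^n,v_0^n)$, each satisfying \eqref{eq:bounds} relative to its own data. Then a subsequence converges in the sense of \eqref{eq:conv} to a global regular solution with data $(\rho_0,v_0)$. This solution satisfies \eqref{eq:bounds} and the properties listed in the second paragraph of Theorem \ref{thm:main}.
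\end{prop}

\begin{proof}
\emph{Step 1: the velocities.} We claim that $(v^n)$ is bounded in $L_2(0,T;V)$ for all $T$. In a bounded domain, this is Poincar\'e's inequality. If $B$ is a ball or the torus, then
$$\|w\|_{L_2(B)}\leq C\bigl(\|\nabla w\|_{L_2(B)}+\|\sqrt\rho\,w\|_{L_2(B)}\bigr),$$
where $C$ depends only on $B$, $\rho^*$ and a positive lower bound for $\int_B\rho\,dx$. On the torus, the mass is conserved. In the plane, we have $\int\rho_0^n|X^n(t,y)-y|^2dy\leq Ct^2$. As $\rho_0\not\equiv0$, Chebyshev's inequality provides a ball $B$ such that $\int_B\rho^n(t)\,dx$ is bounded from below for $t\leq T$ and large $n$. This proves the claim. After extraction, $v^n\rightharpoonup v$ in $L_2(0,T;V)$ for all $T$. Let $X$ be the flow of $v$, and set $\rho(t):=\rho_0\circ X(t)^{-1}$.

\smallbreak
\emph{Step 2: the flows.} Take $f_0\in L_2\cap L_\infty(\R^2)$ and set $f^n(t):=f_0\circ X^n(t)^{-1}$. Then $f_t^n=-\div(f^nv^n)$ is bounded in $L_2(0,T;H^{-1}_{loc})$, so that $(f^n)$ is relatively compact in $\cC([0,T];H^{-1}_{loc})$. This allows us to pass to the limit in $f^nv^n$. By uniqueness for the transport equation, $f^n(t)\rightharpoonup f_0\circ X(t)^{-1}$ in $L_2$ for all $t$. The convergence is strong, since all these functions have the same $L_2$ norm.

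Thus the unitary operators $f\mapsto f\circ X^n(t)^{-1}$ converge strongly, and so do their inverses. It follows that $X^n(t)\to X(t)$ locally in measure, and that the corresponding operators on $L_2(\Omega)$ converge strongly. For $\zeta\in\cC_c(\R^2)$, we have $\zeta\rho^n=(\rho_0^n\,\zeta\circ X^n)\circ(X^n)^{-1}$. Hence $\rho^n(t)\to\rho(t)$ in $L_{p,loc}$. In particular $\sqrt{\rho^n}\,v^n\rightharpoonup\sqrt\rho\,v$, and the limit is in $L_\infty(\R_+;L_2)$.

\smallbreak
\emph{Step 3: the momentum equation.} For all $t$, the functions $Z^n:=\sqrt{\rho_0^n}\,(X^n-y)$ converge weakly in $L_2$ to $\sqrt{\rho_0}\,(X-y)$. Moreover $Z^n_t=\sqrt{\rho_0^n}\,u^n$ is bounded in $L_\infty(\R_+;L_2)$, and $\sqrt t\,Z^n_{tt}$ is bounded in $L_2(\R_+;L_2)$. Consequently,
$$
\sqrt{t\rho_0^n}\,u^n_t\rightharpoonup\sqrt{t\rho_0}\,u_t\ \hbox{ in }L_2(\R_+;L_2),\qquad
\sqrt{\rho_0^n}\,u^n(t)\rightharpoonup\sqrt{\rho_0}\,u(t)\ \hbox{ in }L_2\ \hbox{ for all }t>0,
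$$
and the limit satisfies \eqref{eq:bounds}. For $\phi\in\cV$, Step 2 shows that $\sqrt{\rho_0^n}\,\phi\circ X^n(t)$ converges strongly in $L_2$ for all $t$. So \eqref{eq:mixed} passes to the limit. Furthermore, \eqref{eq:weakL} for $u^n$ gives in the limit
\begin{equation}\label{eq:initial}
|\langle u(t),\phi\circ X(t)\rangle-\langle v_0,\phi\rangle|\leq C_\phi(t+\sqrt t).
\end{equation}
These two facts imply \eqref{eq:weakL}. Hence $(\rho,v)$ is a regular finite energy solution. By Lemma \ref{l:stokes} with $a=-u_t$, there is a pressure $P$ such that
$$(\rho v)_t+\div(\rho v\otimes v)=(\rho_0u_t)\circ X^{-1}=\Delta v-\nabla P,$$
and $\sqrt t\,\nabla^2v$ and $\sqrt t\,\nabla P$ belong to $L_2(\R_+;L_2)$.

\smallbreak
\emph{Step 4: the energy.} By \eqref{eq:test} with $w=v$, we have $\frac d{dt}\|u\|_\cH^2=-2\|\nabla v\|_2^2$ for $t>0$. By \eqref{eq:initial}, $\langle u(t),\phi\rangle\to\langle v_0,\phi\rangle$ as $t\to0$ for all $\phi\in\cV$. Since $v_0=\Pi v_0$, this remains true for $\phi=v_0$. Together with $\|u(t)\|_\cH\leq\|v_0\|_\cH$, it gives $u(t)\to v_0$ in $\cH$. This proves \eqref{eq:energy} and that $u\in\cC(\R_+;\cH)$. Composing with $X(t)^{-1}$ yields the time continuity of $\rho$ and $\sqrt\rho\,v$.

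Finally, the limit satisfies the energy equality, whereas $(\rho^n,v^n)$ satisfies the first line of \eqref{eq:bounds} with an initial energy that tends to $E_0$. So the weak convergence of the pair $(\sqrt{\rho_0^n}\,u^n(t),\nabla v^n)$ in $L_2(\Omega)\times L_2((0,t)\times\Omega)$ is strong. With Step 2, this gives \eqref{eq:conv}.
\end{proof}

Now let $(\rho_0,v_0)$ satisfy \eqref{eq:data}. We may replace $v_0$ by $\Pi v_0$. Choose $v_0^n\in\cV$ with $v_0^n\to v_0$ in $\cH$, then $\ep_n\in(0,\rho^*)$ such that $\ep_n(1+\|v_0^n\|_2^2)\to0$. Set $\rho_0^n:=\max(\rho_0,\ep_n)$. Then $\sqrt{\rho_0^n}\,v_0^n\to\sqrt{\rho_0}\,v_0$ in $L_2$. Propositions \ref{p:apriori} and \ref{p:compact} provide a global regular solution that satisfies \eqref{eq:bounds}, \eqref{eq:energy} and the regularity properties stated in Theorem \ref{thm:main}.\qed


\section{The proof of uniqueness}\label{s:uniqueness}

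We shall compare an arbitrary finite energy solution with the regular one constructed above.

\begin{prop}\label{p:unique}
Let $(\rho^1,v^1)$ and $(\rho^2,v^2)$ be finite energy solutions on $[0,T)$, with data $(\rho_0,v_0^1)$ and $(\rho_0,v_0^2)$ satisfying \eqref{eq:data} and \eqref{eq:kappa}. Assume that the second one is regular. Then \eqref{eq:holder} holds. The constants $C$ and $\alpha>0$ depend only on $\Omega$, $T$, $\rho^*$ and on bounds for $u^i$ in $L_\infty(0,T;\cH)$, $\nabla v^i$ in $L_2(0,T;L_2)$ and $\sqrt t\,u^2_t$ in $L_2(0,T;\cH)$.
\end{prop}

We keep the notation $\du$, $\dX$ and $[f]$ of Section \ref{s:results}, and set
$$I(t):=\int_0^t\|\du\|_\cH^2\,d\tau\qquad\hbox{and}\qquad\omega(s):=s\log(e+1/s),\quad\omega(0):=0.$$
The function $\omega$ is increasing. By \eqref{eq:flow} and the energy bounds,
\begin{equation}\label{eq:dX}
\|\dX(t)\|_\cH^2\leq tI(t)\qquad\hbox{and}\qquad I(t)\leq Ct.
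\end{equation}
The next lemma is the only place where a logarithm is lost.

\begin{lem}\label{l:comp}
For all $f\in V$ with $\nabla f\in H^1$, we have
$$\|[f]\|_\cH^2\leq C\,\omega\bigl(\|\dX\|_\cH^2\bigr)\|\nabla f\|_{H^1}^2\quad\hbox{with }\ C=C(\Omega,\rho^*).$$
\end{lem}

\begin{proof}
If $\Omega$ has a boundary, extend $f$ to a function of $H^2(\R^2)$ with norm at most $C\|\nabla f\|_{H^1}$. Let $f_\ep:=\theta_\ep*f$. As both flows preserve the measure,
$$\|[f]\|_\cH\leq2\sqrt{\rho^*}\,\|f-f_\ep\|_2+\|\nabla f_\ep\|_{L_\infty(\R^2)}\|\dX\|_\cH.$$
If $\|\dX\|_\cH>0$, we apply \eqref{eq:moll} with $\ep=\|\dX\|_\cH$. Otherwise $[f]=0$ in $\cH$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:unique}]
\emph{Step 1: the equation for the difference.} Let $\phi\in\cV$. For $t>0$, we differentiate $\langle u^1,\phi\circ X^1\rangle$ by means of \eqref{eq:weakL}, and $\langle u^2,\phi\circ X^1\rangle$ by the Leibniz rule. Equality \eqref{eq:mixed} for the second solution gives
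$$\langle u^2_t,\phi\circ X^1\rangle=\langle u_t^2,[\phi]\rangle-(\nabla v^2,\nabla\phi).$$
So the derivative of $\langle\du,\phi\circ X^1\rangle$ is
\begin{equation}\label{eq:Lambda}
\Lambda_t(\phi):=\langle\du,(v^1\cdot\nabla\phi)\circ X^1\rangle-(\nabla(v^1-v^2),\nabla\phi)-\langle u^2_t,[\phi]\rangle.
\end{equation}
Set $|\phi|_*:=\|\nabla\phi\|_4$ if $\Omega$ has a boundary, and $|\phi|_*:=\|\nabla\phi\|_2+\|\nabla\phi\|_\infty$ otherwise. We claim that
\begin{equation}\label{eq:h}
|\Lambda_t(\phi)|\leq h(t)\,|\phi|_*\quad\hbox{with }\ h\in L_2(0,T),
\end{equation}
for all $\phi\in V$ such that $|\phi|_*$ is finite. If there is no boundary, the first term of \eqref{eq:Lambda} is at most $\|\du\|_\cH\|u^1\|_\cH\|\nabla\phi\|_\infty$, and $\|[\phi]\|_\cH\lesssim t\|\nabla\phi\|_\infty$ by \eqref{eq:dX}. In a bounded domain, the first term is at most $C\|\du\|_\cH\|v^1\|_4\|\nabla\phi\|_4$, and Morrey's inequality gives
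$$\|[\phi]\|_\cH\lesssim\|\dX\|_\cH^{1/2}\|\nabla\phi\|_4\lesssim\sqrt t\,\|\nabla\phi\|_4.$$
In both cases \eqref{eq:h} follows, since $\sqrt t\,u^2_t\in L_2(0,T;\cH)$.

To find the initial value, we write
$$\langle\du,\phi\circ X^1\rangle=\langle u^1,\phi\circ X^1\rangle-\langle u^2,\phi\circ X^2\rangle-\langle u^2,[\phi]\rangle.$$
The last term tends to $0$ with $t$. Hence for almost all $t$ and all $\phi\in\cV$,
\begin{equation}\label{eq:diff}
\langle\du(t),\phi\circ X^1(t)\rangle=\langle v_0^1-v_0^2,\phi\rangle+\int_0^t\Lambda_\tau(\phi)\,d\tau.
\end{equation}

\smallbreak
\emph{Step 2: the definition of $\psi$.} Let $\dot V$ be the space $V$ (modulo constants if there is no boundary) with the norm $\|\nabla\cdot\|_2$. It is a Hilbert space in which $\cV$ is dense.

The left-hand side of \eqref{eq:diff} is bounded by $C\|\nabla\phi\|_2$, uniformly in $t$. In a bounded domain, this is Poincar\'e's inequality. Otherwise we write $\phi=(\phi-\theta*\phi)+\theta*\phi$. The first part is handled by \eqref{eq:moll}, and the second one by \eqref{eq:diff}, \eqref{eq:kappa} and \eqref{eq:h}.

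So \eqref{eq:psi} defines $\psi\in L_\infty(0,T;\dot V)$, and by \eqref{eq:stokes},
\begin{equation}\label{eq:psiH2}
\|\nabla\psi\|_{H^1}\lesssim\|\nabla\psi\|_2+\|\du\|_\cH.
\end{equation}
In the same way, $\phi\mapsto\langle v_0^1-v_0^2,\phi\rangle$ is represented by some $\psi_0\in\dot V$ with $\|\nabla\psi_0\|_2\leq\kappa$.

\smallbreak
\emph{Step 3: the energy inequality for $\psi$.} If there is no boundary, let $S_\ep$ be the convolution with $\theta_\ep$. In a bounded domain, let $S_\ep$ be the spectral projector of the Stokes operator for the eigenvalues less than $1/\ep$. In both cases $S_\ep$ is a self-adjoint contraction of $\dot V$ that converges strongly to the identity, and
$$|S_\ep\phi|_*\leq C_\ep\|\nabla\phi\|_2,\qquad\|\nabla S_\ep\phi\|_{H^1}\leq C\|\nabla\phi\|_{H^1}.$$
The range of $S_\ep$ is contained in the closure of $\cV$ for $|\cdot|_*$. In a bounded domain, this is because $\cV$ is dense in the space of divergence free $W^1_4$ fields that vanish on the boundary (see \cite{G}, Chapter III).

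We may therefore use $S_\ep\phi$ as a test function, for any $\phi\in\dot V$, and \eqref{eq:diff} becomes
$$(\nabla S_\ep\psi(t),\nabla\phi)=(\nabla S_\ep\psi_0,\nabla\phi)+\int_0^t\Lambda_\tau(S_\ep\phi)\,d\tau.$$
By \eqref{eq:h}, we have $S_\ep\psi\in H^1(0,T;\dot V)$, and for almost all $t$,
\begin{equation}\label{eq:Spsi}
\frac12\|\nabla S_\ep\psi(t)\|_2^2=\frac12\|\nabla S_\ep\psi_0\|_2^2+\int_0^t\Lambda_\tau(S_\ep^2\psi)\,d\tau.
\end{equation}

We let $\ep$ tend to $0$ and consider the three terms of \eqref{eq:Lambda}. If there is no boundary, the first one is bounded by Case (b) of \eqref{eq:tri}. In a bounded domain, $S_\ep^2\psi\to\psi$ in $L_2(0,T;H^2)$, so we first pass to the limit and then use Case (a). Either way, this term contributes at most
$$C\int_0^t\|\nabla v^1\|_2\|\nabla\psi\|_2\|\du\|_\cH\,d\tau.$$
The second term converges in $L_1(0,T)$ to $-(\nabla(v^1-v^2),\nabla\psi)$. By \eqref{eq:mixed} and \eqref{eq:stokes},
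$$\|\nabla v^2\|_{H^1}\lesssim A:=\|\nabla v^2\|_2+\|u^2_t\|_\cH.$$
So Lemma \ref{l:comp} shows that $(v^1-v^2)\circ X^1=\du-[v^2]$ belongs to $\cH$ for almost all $t$. We can thus apply \eqref{eq:test}, and get
$$
-(\nabla(v^1-v^2),\nabla\psi)=-\|\du\|_\cH^2+\langle\du,[v^2]\rangle\leq-\|\du\|_\cH^2+CA\,\omega\bigl(\|\dX\|_\cH^2\bigr)^{\frac12}\|\du\|_\cH.
$$
For the third term, Lemma \ref{l:comp} and \eqref{eq:psiH2} give, uniformly in $\ep$,
$$
|\langle u_t^2,[S_\ep^2\psi]\rangle|\leq CA\,\omega\bigl(\|\dX\|_\cH^2\bigr)^{\frac12}\bigl(\|\nabla\psi\|_2+\|\du\|_\cH\bigr).
$$
Inserting these bounds in \eqref{eq:Spsi} and using Young's inequality, we find that $Y:=\|\nabla\psi\|_2^2+I$ satisfies for almost all $t$,
\begin{equation}\label{eq:Y}
Y(t)\leq\kappa^2+C\int_0^t\Bigl((1+\|\nabla v^1\|_2^2)\|\nabla\psi\|_2^2+A^2\,\omega\bigl(\|\dX\|_\cH^2\bigr)\Bigr)d\tau.
\end{equation}

\smallbreak
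\emph{Step 4: Osgood's argument.} The two inequalities of \eqref{eq:dX} yield, when $I(t)>0$,
$$
\omega\bigl(\|\dX\|_\cH^2\bigr)\leq tI\log\Bigl(e+\frac1{tI}\Bigr)\leq tI\log\Bigl(e+\frac C{I^2}\Bigr)\lesssim t\,\omega(I)\leq t\,\omega(Y).
$$
If $I(t)=0$, the left-hand side vanishes. Hence \eqref{eq:Y} implies that
$$
Y(t)\leq Z(t):=\kappa^2+\int_0^t\gamma\,\omega(Y)\,d\tau\quad\hbox{with}\quad\gamma:=C\bigl(1+\|\nabla v^1\|_2^2+tA^2\bigr)\in L_1(0,T).
$$
Assume that $\kappa>0$. From $Z'\leq\gamma\,\omega(Z)$, we deduce that
$$\frac d{dt}\log(e+1/Z)\geq-\gamma\log(e+1/Z).$$
Therefore $e+1/Z(T)\geq\kappa^{-2\alpha}$ with $\alpha:=\exp(-\int_0^T\gamma\,dt)$. If $\kappa^{-2\alpha}\geq2e$, this gives $I(T)\leq2\kappa^{2\alpha}$. Otherwise \eqref{eq:holder} follows from $I(T)\leq CT$. Finally, if \eqref{eq:kappa} holds with $\kappa=0$, then it holds with every $\kappa>0$, and so $I(T)=0$.
\end{proof}

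\begin{proof}[End of the proof of Theorems \ref{thm:main} and \ref{thm:stab}]
Let $(\rho^2,v^2)$ be the solution of Section \ref{s:existence}, and let $(\rho^1,v^1)$ be any finite energy solution with the same data. Proposition \ref{p:unique} with $\kappa=0$ shows that $u^1=u^2$ and $X^1=X^2$ almost everywhere on $\{\rho_0>0\}$. The measures $\rho^i\,dx$ and $\rho^iv^i\,dx$ are the images of $\rho_0\,dy$ and $\rho_0u^i\,dy$ under $X^i$. Hence $\rho^1=\rho^2$, and $v^1=v^2$ wherever the density is positive.

Subtracting the two equalities \eqref{eq:weak}, we now get $(\nabla(v^1-v^2),\nabla\phi)=0$ for almost all $t$ and all $\phi\in\cV$. So $v^1(t)-v^2(t)$ is constant. As it vanishes on a set of positive measure, it is zero. This proves Theorem \ref{thm:main}.

In particular, every finite energy solution with data \eqref{eq:data} is regular and satisfies \eqref{eq:bounds}. Part (ii) of Theorem \ref{thm:stab} thus follows from Proposition \ref{p:unique}. Part (i) follows from Proposition \ref{p:compact}, the whole sequence being convergent because the limit is unique.
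\end{proof}


\section{Appendix}

It remains to prove Lemma \ref{l:density} for $\Omega=\R^2$. One would like to cut off the stream function of $w$. However, an ordinary cut-off creates velocity in places where $w$ is small and the density is not. We first construct cut-off functions whose gradient vanishes on a given set of small capacity. Then we count the squares where this construction is not available.

All squares are closed. For a square $Q$, we denote by $\ell_Q$ its side length and by $\lambda Q$ the concentric square of side $\lambda\ell_Q$. We fix $\zeta\in\cC_c^\infty(B(0,4))$ equal to $1$ on $B(0,3)$.

\begin{lem}\label{l:cutoff}
There exist $\ep_0>0$ and $C$ with the following property. Let $Q$ be a unit square, and $\eta$ a Lipschitz function on $3Q$ with $\|\eta\|_{H^1(3Q)}\leq\ep_0$. Then there is a smooth function $\xi:\R^2\to[0,1]$, supported in $2Q$ and equal to $1$ on $\frac32Q$, such that
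$$\|\nabla\xi\|_\infty+\|\nabla^2\xi\|_2\leq C\qquad\hbox{and}\qquad\nabla\xi=0\ \hbox{ on }\ E:=\{x\in2Q:\eta(x)\geq1\}.$$
\end{lem}

\begin{proof}
We may assume that $Q$ is centered at $0$ and that $E$ is not empty. The compact set $K:=\{x\in\frac52Q:\eta(x)\geq\frac12\}$ is a neighborhood of $E$. Its capacity relative to $B(0,3)$ is $O(\ep_0^2)$. Let $\nu$ be its equilibrium measure. Thus $\nu$ is supported in $K$, its mass $|\nu|$ is the capacity, and its Green potential is at most $1$, with equality in the interior of $K$. Set
$$r_k:=20^{-k},\qquad m_k(x):=\nu(B(x,r_k))\qquad\hbox{and}\qquad s_k(x):=m_{k-1}(x)-m_k(x),$$
where the balls are open. On $K\times K$, the sum $\sum_{k\geq0}1_{\{|x-y|<r_k\}}$ differs from $2\pi/\log20$ times the Green function by a bounded quantity. So, if $\ep_0$ is small enough,
\begin{equation}\label{eq:potential}
\sum_{k\geq0}s_k\leq|\nu|,\qquad\sum_{k\geq0}m_k\leq3\ \hbox{ on }K,\qquad\sum_{0\leq k<n}m_k>1\ \hbox{ on }E
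\end{equation}
for some integer $n$. The last sum can be taken finite because $E$ is compact and the $m_k$ are lower semicontinuous.

Call $y$ a $k$-center if $m_k(y)>s_k(y)$. Two $k$-centers $y$ and $y'$ cannot satisfy $2r_k\leq|y-y'|\leq19r_k$. Indeed, this would give $m_k(y')\leq s_k(y)<m_k(y)$, and the reverse inequality by symmetry. Let $Y_k$ be a maximal set of $k$-centers at mutual distances at least $2r_k$. It is finite, and its points are in fact more than $19r_k$ apart. For $y\in Y_k$, put $w_y:=\nu(B(y,3r_k))$, so that $0<w_y\leq2m_k(y)$.

We start from a fixed $\Phi_0\in\cC_c^\infty(\R^2)$, supported in $2Q$ and equal to $1$ on $\frac32Q$, and flatten it one scale after the other. Given $\Phi_k$, we set
$$N_k(S):=\max_{1\leq i\leq3}r_k^{i-1}\sup_S|\nabla^i\Phi_k|,\qquad\Gamma_k(x):=N_k(B(x,20r_k)),\qquad A:=2N_0(\R^2),$$
and we define $\Phi_{k+1}:=\Phi_k-h_k$, where
$$
h_k(x):=\sum_{y\in Y_k}\tau_y\,\zeta\Bigl(\frac{x-y}{r_k}\Bigr)\bigl(\Phi_k(x)-\Phi_k(y)\bigr),\qquad
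\tau_y:=\min\Bigl(1,\frac{Aw_y}{N_k(B(y,4r_k))}\Bigr).
$$
By the choice of $\tau_y$,
\begin{equation}\label{eq:hk}
|\nabla^ih_k|\leq CA\,r_k^{1-i}\sum_{y\in Y_k}w_y\,1_{B(y,4r_k)}\quad\hbox{for }\ 0\leq i\leq3.
\end{equation}

We claim that $\Gamma_k(x)=0$ implies $\Gamma_{k+1}(x)=0$, and that for some absolute constant $C_1$,
\begin{equation}\label{eq:Gamma}
\Gamma_{k+1}(x)\leq\bigl(\Gamma_k(x)-Am_k(x)+C_1As_k(x)\bigr)_+.
\end{equation}
Indeed, $\Gamma_{k+1}(x)$ only involves the ball $B(x,r_k)$. At most one $y\in Y_k$ contributes to $h_k$ there. It satisfies $|x-y|<5r_k$, whence $B(y,4r_k)\subset B(x,20r_k)$. This gives the first assertion. For \eqref{eq:Gamma}, there are two cases.
\begin{itemize}
\item Suppose that $|x-y|<2r_k$ for some $y\in Y_k$. Then $\nabla\Phi_{k+1}=(1-\tau_y)\nabla\Phi_k$ on $B(x,r_k)$, so that $\Gamma_{k+1}(x)\leq(N_k(B(y,4r_k))-Aw_y)_+$. Since $w_y\geq m_k(x)$, we get \eqref{eq:Gamma}.
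\item Otherwise, $x$ is not a $k$-center, by maximality of $Y_k$. So $m_k(x)\leq s_k(x)$. If some $y$ contributes, then $w_y\leq2m_k(y)\leq2s_k(x)$. By \eqref{eq:hk}, $\Gamma_{k+1}(x)\leq\Gamma_k(x)+CAs_k(x)$, and \eqref{eq:Gamma} follows again.
\end{itemize}

Take $\ep_0$ so small that $C_1|\nu|\leq1/2$. As $\Gamma_0\leq A/2$, Inequality \eqref{eq:Gamma} gives $\|\nabla\Phi_n\|_\infty\leq A$. If $\Gamma_n(x)$ were positive at some $x\in E$, then all the $\Gamma_k(x)$ with $k\leq n$ would be positive. Summing \eqref{eq:Gamma} and using \eqref{eq:potential} would give $\Gamma_n(x)<0$. Hence $\nabla\Phi_n=0$ on $E$.

Next, let $c_k^2:=\sum_{y\in Y_k}w_y^2$. We have $c_k^2\leq4\int m_{k-1}\,d\nu$, and thus $\sum_kc_k^2\lesssim|\nu|$ by \eqref{eq:potential}. For $j\leq k$, an integration by parts and \eqref{eq:hk} yield
$$|(\nabla^2h_j,\nabla^2h_k)|\lesssim\|\nabla^3h_j\|_2\|\nabla h_k\|_2\lesssim20^{j-k}c_jc_k.$$
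Therefore $\|\nabla^2\Phi_n\|_2\leq C$, independently of $n$. Finally, \eqref{eq:hk} gives $\|\Phi_n-\Phi_0\|_\infty\leq1/4$ for small $\ep_0$. So we may take $\xi:=\beta(\Phi_n)$, where $\beta:\R\to[0,1]$ is smooth, vanishes on $(-\infty,\frac13]$ and equals $1$ on $[\frac23,\infty)$.
\end{proof}

\begin{lem}\label{l:count}
Let $0<\delta<1$, and let $\sigma$ be a finite absolutely continuous positive measure on $\R^2$. The number of dyadic squares $Q$ such that
\begin{equation}\label{eq:spread}
\sigma\bigl(3Q\setminus B(z,\delta\ell_Q)\bigr)>\delta\quad\hbox{for all }\ z\in\R^2
\end{equation}
is at most $C_\delta\,\sigma(\R^2)$.
\end{lem}

\begin{proof}
Choose an even integer $m$ with $3\cdot2^{-m}\leq\delta$. Sort the squares $Q=2^{-k}(n+[0,1]^2)$ into $9m$ classes, according to $k$ modulo $m$ and $n\in\Z^2$ modulo $3$. As $2^m\equiv1$ modulo $3$, the triples of two squares of the same class are nested or have disjoint interiors. So the triples of finitely many squares of one class that satisfy \eqref{eq:spread} form a forest for inclusion.

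If a vertex $3Q$ has at most one child, then what remains of $3Q$ after removing that child has measure more than $\delta$. These remainders do not overlap, so there are at most $\sigma(\R^2)/\delta$ such vertices. The other vertices are fewer than the leaves.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:density} in the plane]
Dividing $\rho$ by a constant, we may assume that $\rho\leq1$. Write $w=\nabla^\perp\Psi$ and set $\cD\Psi:=(\nabla^2\Psi,\sqrt\rho\,\nabla\Psi)$. We say that $\Psi$ is \emph{approximable} if $\cD\Psi$ lies in the closure of $\cD(\cC_c^\infty)$ in $L_2$. This closure is a linear space, and is thus weakly closed. We have to prove that $\Psi$ is approximable whenever $\cD\Psi\in L_2$.

\smallbreak
\emph{Step 1: reductions.} The functions of $H^2(\R^2)$ are approximable. As $\theta$ is even, $\Psi-\theta*\Psi$ is in $H^2$. We may therefore assume that $\Psi$ is smooth.

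If $\Psi$ is also bounded, then it is approximable. Indeed, the interpolation inequality
$$\|\nabla\Psi\|_{L_2(B(0,4R))}\lesssim R\|\nabla^2\Psi\|_2+\|\Psi\|_\infty$$
shows that $\cD(\zeta(\cdot/R)\Psi)$ is bounded in $L_2$ for $R\geq1$. It thus converges weakly to $\cD\Psi$.

\smallbreak
\emph{Step 2: good and bad squares.} Let $C_0$ be a large absolute constant. A dyadic square $Q$ is \emph{good} if there is a smooth $\xi_Q:\R^2\to[0,1]$, supported in $2Q$ and equal to $1$ on $\frac32Q$, such that
\begin{equation}\label{eq:good}
\|\nabla\xi_Q\|_\infty+\|\cD\xi_Q\|_2\leq C_0/\ell_Q.
\end{equation}
Otherwise it is \emph{bad}. All the squares with $\ell_Q\leq1$ are good.

The function $g:=|\nabla\Psi|$ is locally Lipschitz, and both $\nabla g$ and $\sqrt\rho\,g$ are in $L_2$. Let $\lambda_Q$ be the largest element of $\{0\}\cup2^\Z$ such that $g\geq\lambda_Q$ on at least half of $3Q$. We claim that
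\begin{equation}\label{eq:bad}
\sum_{Q\ \rm bad}\lambda_Q^2<\infty.
\end{equation}
For $\lambda\in2^\Z$, consider the measure
$$\sigma_\lambda:=\bigl(\lambda^{-2}|\nabla g|^2\,1_{\{\lambda/2<g<\lambda\}}+\rho\,1_{\{g>\lambda/2\}}\bigr)\,dx.$$
We have $\sum_\lambda\lambda^2\sigma_\lambda(\R^2)\lesssim\|\cD\Psi\|_2^2$. By Lemma \ref{l:count}, it suffices to find an absolute constant $\delta$ such that $Q$ is good whenever $\lambda_Q=\lambda$ and $\sigma_\lambda(3Q\setminus B(z,\delta\ell_Q))\leq\delta$ for some $z$.

For such $Q$ and $z$, let $\eta_1:=\min(1,(2-2g/\lambda)_+)$. Let $\eta_2$ be equal to $1$ on $B(z,\delta\ell_Q)$, to $0$ outside $B(z,\sqrt\delta\,\ell_Q)$, and harmonic in between. Then $\eta:=\max(\eta_1,\eta_2)$ satisfies
$$\int_{3Q}|\nabla\eta|^2\,dx\leq4\delta+C/|\log\delta|,$$
and vanishes on at least one third of $3Q$ if $\delta$ is small. By Poincar\'e's inequality, Lemma \ref{l:cutoff} applies after rescaling, provided $\delta$ is small enough. The gradient of the resulting function $\xi_Q$ vanishes on $\{g\leq\lambda/2\}\cup B(z,\delta\ell_Q)$. Hence $\int\rho|\nabla\xi_Q|^2dx\lesssim\delta\ell_Q^{-2}$, and $Q$ is good. This proves \eqref{eq:bad}.

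Set $\gamma_Q:=(|7Q|^{-1}\int_{7Q}g^3\,dx)^{1/3}$. By Morrey's inequality,
\begin{equation}\label{eq:osc}
\mathop{\rm osc}_{7Q}\Psi\lesssim\ell_Q\gamma_Q.
\end{equation}
Let $\widehat Q$ be the parent of $Q$. The function $(g-2\lambda_{\widehat Q})_+$ vanishes on at least half of $3\widehat Q\subset7Q$. So the Sobolev-Poincar\'e inequality with exponents $6/5$ and $3$ gives
\begin{equation}\label{eq:gammaQ}
\gamma_Q\leq2\lambda_{\widehat Q}+C\|G\|_{L_2(Q)}\quad\hbox{with}\quad G:=\bigl(\cM(|\nabla g|^{6/5})\bigr)^{5/6}\in L_2(\R^2),
\end{equation}
where $\cM$ is the Hardy-Littlewood maximal operator.

\smallbreak
\emph{Step 3: the case where arbitrarily large good squares have a vertex at the origin.} Fix a quadrant that contains arbitrarily large ones. Let $Q_k$ be the square of side $2^k$ in that quadrant with a vertex at $0$. If $Q_k$ is good, then
$$\cD\bigl(\xi_{Q_k}(\Psi-\Psi(0))\bigr)=\xi_{Q_k}\cD\Psi+e_k,$$
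where $e_k$ is supported in the annulus $A_k:=\{2^{k-2}\leq|x|\leq2^{k+2}\}$. By \eqref{eq:good} and \eqref{eq:osc}, $\|e_k\|_2\lesssim\gamma_{Q_k}$. Moreover $\xi_{Q_k}\cD\Psi\to\cD\Psi$ in $L_2$.

Suppose that there are arbitrarily large good $Q_k$ with a bad parent. Along this subsequence $\gamma_{Q_k}$ is bounded, by \eqref{eq:bad} and \eqref{eq:gammaQ}. Hence $e_k\rightharpoonup0$, and $\Psi$ is approximable.

Otherwise, $Q_k$ is good for all $k\geq k_0$, for some $k_0\geq1$. The averages of $g$ on $A_k$ and $A_{k+1}$ differ by at most $C\|\nabla g\|_{L_2(A_k\cup A_{k+1})}$. By the Cauchy-Schwarz inequality, they are $O(\sqrt k)$. By Poincar\'e's inequality, so is $\gamma_{Q_k}$. As the annuli have bounded overlap,
$$
\biggl\|\frac1{H_N}\sum_{k=k_0}^N\frac{e_k}k\biggr\|_2^2\lesssim\frac1{H_N}\longrightarrow0,\quad\hbox{where }\ H_N:=\sum_{k=k_0}^N\frac1k.
$$
Taking the same convex combinations of the functions $\xi_{Q_k}(\Psi-\Psi(0))$, we see that $\Psi$ is approximable.

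\smallbreak
\emph{Step 4: the remaining case.} Every infinite increasing chain of dyadic squares eventually has a vertex at the origin. So each point now lies in a maximal good square. The family $\cP$ of these squares tiles the plane, and their sides are at least $1$. If $2Q$ meets $B(0,R)$ and $\ell_Q>2R$, then $Q$ has a vertex at $0$. Hence the family $\{2Q:Q\in\cP\}$ is locally finite. The parents of the squares of $\cP$ are bad, so \eqref{eq:bad} and \eqref{eq:gammaQ} give
\begin{equation}\label{eq:sum}
\sum_{Q\in\cP}\gamma_Q^2<\infty.
\end{equation}

For $Q\in\cP$, set $\chi_Q:=\xi_Q^4$ and $W_Q:=|\cD\xi_Q|+|\nabla\xi_Q|^2$. Then
$$|\nabla\chi_Q|\lesssim\sqrt{\chi_Q}/\ell_Q,\qquad|\cD\chi_Q|\lesssim\sqrt{\chi_Q}\,W_Q\qquad\hbox{and}\qquad\|W_Q\|_2\lesssim1/\ell_Q.$$
Let $M>0$, and let $T_M(s):=\max(-M,\min(s,M))$. We put $F_Q:=\Psi$ if $|\Psi|\leq M$ on $2Q$. Otherwise, $F_Q$ is the constant equal to the value of $T_M(\Psi)$ at the center of $Q$. Choose a total order $\prec$ on $\cP$ in which larger squares come first, and define
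$$\Psi_M:=\sum_{Q\in\cP}F_Q\,\chi_Q\prod_{Q'\prec Q}(1-\chi_{Q'}).$$
The coefficients of the $F_Q$ form a smooth partition of unity. So $\Psi_M$ is smooth and bounded by $M$, and it coincides with $\Psi$ on any given ball when $M$ is large. In view of Step 1, it only remains to show that $\cD\Psi_M$ is bounded in $L_2$, uniformly in $M$.

Fix $x$. List the squares of $\cP$ with $x\in2Q$ in increasing order $Q_1\prec\dots\prec Q_n$, stopping at the first one that contains $x$. We use the index $i$ for the objects attached to $Q_i$. Near $x$ we have $\chi_n=1$ and $\Psi_M=U_1$, where
$$U_n:=F_n\qquad\hbox{and}\qquad U_i:=\chi_iF_i+(1-\chi_i)U_{i+1}.$$
For $k\geq i$, we have $2Q_k\subset7Q_i$, so $F_k(x)$ is a value taken by $T_M(\Psi)$ on $7Q_i$. By \eqref{eq:osc}, $|F_i-U_{i+1}|\lesssim\ell_i\gamma_i$ at $x$. A downward induction then gives $|\nabla U_i|\leq g+C\sum_{k\geq i}\gamma_k$ at $x$. By the Leibniz rule, we get at that point
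$$|\cD U_i|\leq\chi_i|\cD\Psi|+(1-\chi_i)|\cD U_{i+1}|+C\sqrt{\chi_i}\,R_i,$$
with
$$R_i:=\ell_i\gamma_iW_i+\frac1{\ell_i}\Bigl(g+\sum_{k>i}\gamma_k\Bigr).$$
Let $p_i:=\prod_{k<i}(1-\chi_k)$, so that $\sum_ip_i^2\chi_i\leq\sum_ip_i\chi_i=1$. Iterating and using the Cauchy-Schwarz inequality, we obtain
$$|\cD\Psi_M|\leq|\cD\Psi|+C\sum_ip_i\sqrt{\chi_i}\,R_i\leq|\cD\Psi|+C\Bigl(\sum_iR_i^2\Bigr)^{\frac12}.$$
The list contains at most nine squares of each size, whence $\sum_{i<k}\ell_i^{-1}\lesssim\ell_k^{-1}$. Therefore, everywhere in $\R^2$,
$$
|\cD\Psi_M|^2\lesssim|\cD\Psi|^2+\sum_{Q\in\cP}\Bigl(\ell_Q^2\gamma_Q^2W_Q^2+\frac{g^2}{\ell_Q^2}\,1_{2Q}\Bigr)+\Bigl(\sum_{Q\in\cP}\frac{\gamma_Q}{\ell_Q}\,1_{2Q}\Bigr)^2.
$$
The integral of the first sum is at most $C\sum\gamma_Q^2$. The same is true of the last term, by duality: for $0\leq f\in L_2$,
$$
\sum_{Q\in\cP}\frac{\gamma_Q}{\ell_Q}\int_{2Q}f\,dx\lesssim\sum_{Q\in\cP}\gamma_Q\|\cM f\|_{L_2(Q)}\lesssim\Bigl(\sum_{Q\in\cP}\gamma_Q^2\Bigr)^{\frac12}\|f\|_2.
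$$
By \eqref{eq:sum}, $\cD\Psi_M$ is thus bounded in $L_2$. It converges weakly to $\cD\Psi$ as $M\to\infty$, and $\Psi$ is approximable.
\end{proof}


\end{document}
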